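\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\s}{\mathsf s}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\ba}{\mathbf a}
\newcommand{\bq}{\bar q}
\newcommand{\vp}{\varphi}

\begin{document}

\title{On the conformal spectra of higher-spin chains\\ and fused Forrester-Baxter models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the complete low-lying spectrum, with multiplicities, of the
integrable spin-$k/2$ XXZ chain, for every $k\ge1$, every twist and every
anisotropy $0\le\gamma\le\pi/(k+1)$. At $\gamma=0$, where the chain is the
Takhtajan-Babujian antiferromagnet, the scaled spectrum converges to that of
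the level-$k$ $SU(2)$ Wess-Zumino-Witten model. For $\gamma>0$, it converges
to that of a $\Z_k$ parafermion and a free boson. The torus partition
functions converge as well.

We deduce that, in the same range, the spectra of the critical $k\times k$
fused Forrester-Baxter models are generated by coset branching functions.
The proof makes no string hypothesis and uses no free-fermion point.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

\subsection{Motivation}

Characters of Virasoro and affine algebras occur in solvable lattice models
in two ways. Away from criticality, they are generating functions of weighted
paths \cite{fb,djkmo}. This occurrence is well understood. Foda and Welsh
\cite{fw} turned Forrester-Baxter paths into fermionic sums, including those
of \cite{bms}, and Welsh \cite{welsh} did so for every minimal character.

At criticality, the same characters should count the eigenvalues of the
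transfer matrix that lie within $O(1/L)$ of the ground state, where $L$ is the
width of the lattice. This expectation is what gives the fermionic sums their
physical meaning, and they were first found by counting Bethe strings
\cite{km}. Such counts assume the string hypothesis, or assume that the
positions of the zeros of an eigenvalue are known.

For higher spin, the predictions date from the 1980s. Affleck
\cite{affleck,agsz} argued that the spin-$k/2$ chain of Takhtajan and Babujian
\cite{takh,bab} is described by the level-$k$ Wess-Zumino-Witten model. The
operator content of the anisotropic chain was proposed in \cite{dsz,am}. Coset
theories were proposed for the unitary fused RSOS models in \cite{br,kp}, and
for the fused Forrester-Baxter models by Tartaglia and Pearce \cite{tp}.

The rigorous results in the literature concern spin $1/2$. Kozlowski
\cite{koz} obtained the finite-size expansion of a class of states with real
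Bethe roots, and \cite{fgk} treats the quantum transfer matrix. The six-vertex
height function is now known to converge to the Gaussian free field
\cite{dklm,openai,adhlm}. For $k\ge2$, even the ground state has complex
roots, and we know of no earlier proof of the predicted spectrum or central
charge.

Here we prove these predictions for all $k$, when $0\le\gamma\le\pi/(k+1)$.
They are expected to persist for $\pi/(k+1)<\gamma<\pi/k$, but we do not reach
that range.

\subsection{Overview of content of paper}

The results are Theorems \ref{main}, \ref{torus} and \ref{rsos}. For the
Takhtajan-Babujian chain, the first says that the low-lying energies are
\[
Le_\infty+\frac{2\pi^2}{L}(\Delta+\bar\Delta)+o(1/L),\qquad\text{where}\qquad
\sum q^{\Delta}\bq^{\bar\Delta}=\sum_{l=0}^k\chi_l(q)\chi_l(\bq),
\]
and the $\chi_l$ are the level-$k$ characters of $\widehat{sl}_2$. Our
$\Delta$ and $\bar\Delta$ include the shift by $-1/24$ times the central
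charge $3k/(k+2)$.

In Section \ref{TSec}, unitarity of the $R$-matrix bounds every eigenvalue in a
strip. In Section \ref{LowSec}, we use this to show that low energy alone
forces an eigenvalue to be nearly constant. In Section \ref{RootSec}, a maximum
principle controls its Bethe roots.

In Section \ref{SumSec}, we multiply together the Bethe equations of the roots
to the right of a cut. This confines $\Delta$ and $\bar\Delta$ to a discrete
set. The calculation is a form of the dilogarithm method of \cite{kp,suzuki}.
It uses the $2$-form identity behind dilogarithm identities \cite{fs}, and the
regularity of that form (cf.\ \cite{muller}).

Section \ref{MultSec} concerns multiplicities. By discreteness, they do not
depend on the anisotropy or the twist. Exchanging rows and columns shows that
they are periodic in the total spin. The complexes of Pasquier and Saleur
\cite{ps} then provide two seeds, at $\gamma=\pi/(k+1)$ and
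$\gamma=\pi/(k+2)$. In Section \ref{ResSec}, these seeds become the Weyl
symmetry and the Weyl-Kac formula.

\section{Transfer matrices}\label{TSec}

\subsection{The spin-$k/2$ model}

Fix $k\ge1$. Let $0\le\gamma\le\pi/(k+1)$, and set
\[
\beta=\gamma/\pi,\qquad h=\pi/\beta,\qquad g=1/k-\beta,\qquad
\s(\theta)=\beta^{-1}\sinh\beta\theta .
\]
Thus $h\ge(k+1)\pi$, and $\s(\theta)=\theta$ if $\gamma=0$. We write
$\theta=x+iy$ and $f^{[j]}(\theta)=f(\theta+ij\pi/2)$. The lattice sizes $L$
and $M$ are always even. Positive constants $C$ and $c$ may depend on $k$ and
on an energy bound $K$, but never on $L$, $\gamma$, the twist or the
eigenvalue.

Let $V_j$ be the spin-$j/2$ module of $U_{e^{i\gamma}}(sl_2)$. We use an
orthonormal basis in which the spin $S$ is diagonal, and $S^\pm$ are mutually
transposed with entries $\sqrt{[a][j+1-a]}$, where
$[a]=\sin a\gamma/\sin\gamma$. On $V_1\otimes V_k$, let
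\[
R_1(\theta)=\begin{pmatrix}\s(\theta+i\pi S)&\s(i\pi)S^-\\
\s(i\pi)S^+&\s(\theta-i\pi S)\end{pmatrix}.
\]
Fusion yields matrices $R_j(\theta)$ on $V_j\otimes V_k$ for $j\le k+1$. For a
real twist $\vp$, the transfer matrices on $V_k^{\otimes L}$ are
\[
T_j(\theta)=\operatorname{tr}_{V_j}\bigl(e^{2i\vp S}R_j(\theta)_{0L}\cdots
R_j(\theta)_{01}\bigr).
\]
Put $\alpha_j=\prod_{a=1}^j\s^{[k+j+1-2a]}$. We use the following standard
properties \cite{krs,kr}.
\begin{itemize}
\item[(F1)] The $T_j(\theta)$ commute with each other and with the total spin
$m$. Also $T_1(\theta)^\dagger=T_1(\bar\theta)$, $T_0=1$, and
$T_{j+1}=T_j^{[-1]}T_1^{[j]}-(\s^{[j+k]}\s^{[j-k-2]})^LT_{j-1}^{[-2]}$.
\item[(F2)] $R_j(\theta)/\alpha_j(\theta)$ is unitary when $y=\pi/2$.
\item[(F3)] $R_{k+1}(0)=0$.
\item[(F4)] $R_k$ commutes with the flip of its two factors, and
$R_k(i\pi/2)$ is $\alpha_k(i\pi/2)$ times this flip.
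\end{itemize}
Property (F2) combines the inversion relation
$R_j(\theta)R_j(i\pi-\theta)\propto1$ with the symmetry of $R_j$ and the
reality of $S^\pm$. Our restriction on $\gamma$ is what makes $S^\pm$ real on
$V_{k+1}$.

The Hamiltonian is $H=i\pi T_k^{-1}T_k'$ at $\theta=i\pi/2$. It is Hermitian,
and couples nearest neighbours. At $\gamma=0$ it is the Takhtajan-Babujian
Hamiltonian. By (F1), the $T_j$ are simultaneously diagonalisable. From now
on, \emph{eigenvalue} means a joint eigenvalue, and the same letters denote
it. Spin reversal identifies the spectra for $(m,\vp)$ and $(-m,-\vp)$.

\subsection{The bulk function}

Let $\rho(\theta)=1/(2\pi\cosh\theta)$ and
$U_0(\theta)=\int_{\mathbb R}\rho(\xi)\log|\s(\theta-\xi)|\,d\xi$. Seen from
$0$, the harmonic measure on each edge of the strip $|y|<\pi/2$ is
$\rho(\xi)d\xi$. Hence
\begin{equation}\label{bal}
U_0^{[1]}+U_0^{[-1]}=\log|\s|+G_0 .
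\end{equation}
Here $G_0$ is $ih$-periodic, equals $-\log|\tanh(\theta/2)|$ for
$|y|\le\pi/2$, and vanishes for $\pi/2\le|y|\le h/2$.

Let $\kappa$ be the analytic function on $|y|\le(k+1)\pi/2$ that is positive on
$\mathbb R$ and has $\log|\kappa|=U_0^{[k+1]}+U_0^{[-k-1]}$. By (\ref{bal}),
\begin{equation}\label{kap}
\kappa^{[1]}\kappa^{[-1]}=\s^{[k+1]}\s^{[-k-1]}.
\end{equation}
Define $t=T_1/\kappa^L$ and $t_j=T_j/\prod_{a=1}^j(\kappa^{[j+1-2a]})^L$.
Let $P_j(z_1,\dots,z_j)$ be the continuant, given by $P_0=1$, $P_1=z_1$ and
$P_j=z_jP_{j-1}-P_{j-2}$. Then (F1) says that
$t_j=P_j(t^{[1-j]},t^{[3-j]},\dots,t^{[j-1]})$. In particular,
\begin{equation}\label{tsys}
t_k^{[1]}t_k^{[-1]}=1+t_{k-1}t_{k+1},\qquad
t_{k+1}=t_k^{[\mp1]}t^{[\pm k]}-t_{k-1}^{[\mp2]} .
\end{equation}

\begin{lemma}\label{bound}
For $|y|\le\pi/2$ and $j\le k+1$, every eigenvalue has $|t_j|\le j+1$, and
\[
t_k^{[1]}t_k^{[-1]}=1+O(|\tanh(\theta/2)|^L).
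\]
\end{lemma}

\begin{proof}
By continuity, assume $0<\gamma<\pi/(k+1)$. On $y=\pi/2$, (F2) gives
$|T_j|\le(j+1)|\alpha_j|^L$. In the denominator of $t_j$, pair the factor at
height $b\pi/2$ with the conjugate of that at height $(2-b)\pi/2$. Then
(\ref{kap}) shows that this denominator has modulus $|\alpha_j|^L$. The line
$y=-\pi/2$ follows by conjugation. Since $t_j$ is bounded in the strip, the
maximum principle gives the first claim.

By (F3), $t_{k+1}$ vanishes to order $L$ at $0$. The Schwarz lemma gives
$|t_{k+1}|\le(k+2)|\tanh(\theta/2)|^L$. Now use (\ref{tsys}).
\end{proof}

The \emph{scaled energy} of an eigenvalue is
\[
\E=\frac{iL}{2\pi}\,\frac{t_k'(i\pi/2)}{t_k(i\pi/2)}
=\frac{L}{2\pi^2}(H-Le_\infty),
\]
where $e_\infty=i\pi\sum_{a=1}^k(\log\kappa^{[k+1-2a]})'(i\pi/2)$.

\section{Low-lying eigenvalues}\label{LowSec}

\subsection{The size of an eigenvalue}

Let $b(\xi)=\log|t_k(\xi\pm i\pi/2)|$, and let $x_j+iy_j$ be the zeros of $t_k$
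in $|y|<\pi/2$. Define the \emph{size}
\[
\N=L\int|b(\xi)|e^{-|\xi|}d\xi+L\sum_je^{-|x_j|}\cos y_j .
\]

\begin{lemma}\label{size}
Every eigenvalue has $\E\ge c\N-C$, and $-L\log|t_k(\theta)|\ge c\N-C$ for
$-1\le\theta\le1$.
\end{lemma}

\begin{proof}
As $\log|t_k|=O(|x|)$ at infinity, the Poisson-Jensen formula reads
\begin{equation}\label{PJ}
\log|t_k(\theta)|=\int\frac{\cos y\,\cosh(x-\xi)\,b(\xi)\,d\xi}
{\pi(\cosh^2(x-\xi)-\sin^2y)}
-\frac12\sum_j\log\Bigl(1+\frac{2\cos y\cos y_j}{\cosh(x-x_j)-\cos(y-y_j)}\Bigr).
\end{equation}
Its normal derivative at $i\pi/2$ gives
\[
\E=\frac L{2\pi}\Bigl(-\int\frac{b(\xi)\cosh\xi}{\pi\sinh^2\xi}\,d\xi
+\sum_j\frac{\cos y_j}{\cosh x_j-\sin y_j}\Bigr).
\]
By Lemma \ref{bound}, $b\le C|\tanh(\xi/2)|^L$. So the positive part of $b$
contributes $O(1)$ to $\N$, to $\E$ and to $L\log|t_k(\theta)|$. All other
terms have one sign, and their weights are at least $c$ times those in $\N$.
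\end{proof}

\begin{lemma}\label{flat}
Suppose $\N\le K$ and $L$ is large. There are a sign $\epsilon$ and
$X=\log L-C$ such that
\[
|\log(\epsilon t_k)|\le Ce^{|x|}/L\qquad\text{for }|x|\le X,\ |y|\le3\pi/4 .
\]
Any sequence of such eigenvalues with $L\to\infty$ has a subsequence along
which
\begin{equation}\label{lim}
L\log(\epsilon t_k(\theta))\to-2\pi(\Delta e^\theta+\bar\Delta e^{-\theta})
\end{equation}
locally uniformly. Here $\Delta,\bar\Delta\in[-C,C]$, and
$\E\to\Delta+\bar\Delta$.
\end{lemma}

\begin{proof}
By (\ref{PJ}), the integral of $|\log|t_k||$ over a box of unit width in
$|y|\le\pi/2$ is at most $Ce^{|x|}/L$. Lemma \ref{bound} extends this to
$|y|\le7\pi/8$, for $|x|\le\log L-C$. Now $\log|t_k|$ is subharmonic, and its
Riesz mass is locally bounded by its $L^1$ norm. So for a suitable $X$ there
are no zeros in a neighbourhood of the stated region. Interior estimates for
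harmonic functions then give the bound, with $\epsilon$ the sign of $t_k(0)$.

A limit of $L\log(\epsilon t_k)$ is real on $\mathbb R$, is $O(e^{|x|})$, and
changes sign under $\theta\to\theta+i\pi$. Its Fourier series therefore has
the form (\ref{lim}).
\end{proof}

Thus $\E$ is bounded exactly when $\N$ is. Until Proposition \ref{quant}, we
assume that $\E\le K$, that $m\ge0$, and that the parameters are
\emph{generic}:
\[
0<\gamma<\pi/(k+1),\qquad\gamma/\pi\notin\mathbb Q,\qquad
\vp\notin\pi\Z+\gamma\Z .
\]
We work on the cylinder $\mathbb C/ih\Z$. All estimates are uniform as
$h\to\infty$.

\subsection{The plateau}

\begin{lemma}\label{plateau}
We have $|t|\le C$ for $|y|\le(k+1)\pi/2$. Along a further subsequence, $t$
converges locally uniformly inside this strip to $2\cos\vartheta_l$. Here
$\vartheta_l=\pi(l+1)/(k+2)$ for some $0\le l\le k$, and $\epsilon=(-1)^l$.
\end{lemma}

\begin{proof}
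By (\ref{tsys}) and Lemmas \ref{bound} and \ref{flat}, $|t|\le C$ on the two
segments $|x|\le X$, $y=\pm(k+1)\pi/2$. The function
$\log|T_1|-LU_0^{[k+1]}-LU_0^{[-k-1]}$ is bounded above on the cylinder. It is
subharmonic except for a negative mass of density $L\rho$ on the two lines
through these segments.

Move the mass with $|x|>X$ to the nearer end of its segment, spreading it over
a unit interval. Since $L\rho(x)\le Ce^{X-|x|}$, this changes the function by
at most $C$. The result is subharmonic off the segments, so the maximum
principle gives $|t|\le C$.

In a limit we have $t_k=\epsilon$ and $t_{k+1}=0$, so that
$t^{[\pm k]}=\epsilon t_{k-1}^{[\mp2]}$ by (\ref{tsys}). The right side
continues $t$ boundedly to $|y|<(k+5)\pi/2$, and shows that
$t^{[k+2]}=t^{[-k-2]}$. (This is the periodicity of friezes \cite{cox}.) Thus
$t$ is bounded and entire, and so is a constant $2\cos\vartheta$. Then
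$t_j=\sin(j+1)\vartheta/\sin\vartheta$, and the rest follows.
\end{proof}

\section{The Bethe roots}\label{RootSec}

\subsection{Baxter's equation}

\begin{lemma}\label{Q}
There is a function $Q(\theta)=\prod_{j=1}^{kL/2-m}\s(\theta-\zeta_j)$, with
roots symmetric under conjugation, such that
\begin{equation}\label{TQ}
T_1Q=e^{i\vp}(\s^{[k]})^LQ^{[-2]}+e^{-i\vp}(\s^{[-k]})^LQ^{[2]} .
\end{equation}
If $x_0>0$ and no root has real part $x_0$, then
\begin{equation}\label{prod}
\prod_{\operatorname{Re}\zeta_j>x_0}\Biggl(e^{-2i\vp}
\frac{\s(\zeta_j-ik\pi/2)^L}{\s(\zeta_j+ik\pi/2)^L}
\prod_{\operatorname{Re}\zeta_a<x_0}
\frac{\s(\zeta_j-\zeta_a+i\pi)}{\s(\zeta_j-\zeta_a-i\pi)}\Biggr)=1 .
\end{equation}
\end{lemma}

\begin{proof}
We use a theorem of Tarasov and Varchenko \cite[Section 4]{tv}. If
$e^{i\gamma}$ is not a root of unity, and the inhomogeneities and the twist
are generic, then Bethe vectors form a basis. The corresponding solutions have
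distinct roots, and no factor in their Bethe equations vanishes.

Passing to the homogeneous limit gives a non-zero solution of (\ref{TQ}). It
is $e^{-\beta(kL/2-m)\theta}$ times a polynomial in $e^{2\beta\theta}$ of
degree at most $kL/2-m$. As $x\to\pm\infty$, we have
$T_1/\s^L\to2\cos(\vp\pm\gamma m)$. By genericity, this forces both extreme
coefficients of any such solution to be non-zero. So the solution is unique up
to a scalar, and hence symmetric under conjugation.

Before taking the limit, multiply the Bethe equations of the roots to the
right of $x_0$. The factors that involve two such roots cancel in pairs. The
remaining factors have finite non-zero limits, which gives (\ref{prod}).
\end{proof}

We compare $Q$ with strings of length $k$ and density $L\rho$. Put
\[
U=\sum_{a=1}^kU_0^{[k+1-2a]},\qquad u=\log|Q|-LU,\qquad
v=(\partial_x-i\partial_y)u .
\]
Then $u(\bar\theta)=u(\theta)$, and $v$ is meromorphic off the $k$
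\emph{string lines} $y=(k+1-2a)\pi/2$. By (\ref{bal}),
\begin{equation}\label{coef}
\log|\s^{[\pm k]}|+U^{[\mp2]}-U-\log|\kappa|=-G_0^{[\pm k]} .
\end{equation}
Write $\theta_a=\theta+i\pi(a-\frac{k+1}2)$ for $0\le a\le k+1$, and
$G=G_0^{[-1]}$. Note that $G\ge\sin y/\cosh x$ for $0\le y\le\pi$.

For $0<y<\pi$, divide (\ref{TQ}) at $\theta_1,\dots,\theta_k$ by
$\kappa^Le^{LU}$. This gives a tridiagonal system for the numbers
$Q(\theta_a)e^{-LU(\theta_a)}$, with diagonal entries $t(\theta_a)$. By
(\ref{coef}), the other coefficients have modulus $1$, except that the
coefficient of the term at $\theta_{k+1}$ has modulus $e^{-LG(\theta)}$. By
(\ref{kap}), the determinant is $t_k(\theta)$. Cramer's rule and Lemma
\ref{plateau} now give
\begin{equation}\label{jump}
|t_k(\theta)|e^{u(\theta_a)}\le C_ae^{u(\theta_0)}+Ce^{-LG(\theta)}e^{u(\theta_{k+1})}
\qquad(1\le a\le k),
\end{equation}
where $C_a\le C$ and $C_k=1$. For $a=k$, they give more precisely
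\begin{equation}\label{glue}
v(\theta_k)-v(\theta_0)=\frac d{d\theta}\log\frac{1+\mathfrak b}{t_k},\qquad
|\mathfrak b(\theta)|\le Ce^{-LG(\theta)+u(\theta_{k+1})-u(\theta_0)},
\end{equation}
with $\mathfrak b$ meromorphic.

\subsection{Local bounds}

\begin{lemma}\label{local}
For each $|x_1|\le X$ there is a number $u_1$ such that $u\le u_1+C$ for
$|x-x_1|\le2$ and $|y|\le(k+3)\pi/2$. Consider the part of this box in which
$k\pi/2-3\pi/8\le|y|\le(k+2)\pi/2$, or the whole box if $|x_1|\ge X-2$. There
$Q$ has at most $C$ roots. At any fixed distance from the roots, $u-u_1$ and
$v$ are bounded there.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the box $|x|<X$, $|y|<k\pi/2-3\pi/8$. Each point of its
closure is $\theta_a$ for some $1\le a\le k$ and
$|\operatorname{Im}\theta|\le\pi/2$. Call $\theta_0$ and $\theta_{k+1}$ its
\emph{targets}. Their heights are at distance at least $k\pi/2$ from $h\Z$. By
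(\ref{jump}), its conjugate and Lemma \ref{flat}, $u$ exceeds the larger of its
values at the targets by at most $C$. On the horizontal sides of $\Sigma$, the
excess is at most $Ce^{|x|-X}$.

Let $\mathcal B$ be the box $|x-x_1|\le B$, $|y|\le B$ on the cylinder, where
$B\ge(k+3)\pi/2$. Let $\nu$ be the measure with density $L\rho$ on the parts
$|x|>X$ of the string lines, and with density
\[
C_1\Bigl(\frac1{1+(X-|x|)^2}+\frac A{B^2+(x-x_1)^2}\Bigr)
\]
on $[-X,X]$. Define
\[
W(\theta)=u(\theta)+\int\log|\s(\theta-\zeta)|\,d\nu(\zeta)-A\log|\s(\theta-x_1)| .
\]
This is subharmonic outside the closure of $\Sigma\cup\mathcal B$.

We have $\beta^2|\s(\theta)|^2=\sinh^2\beta x+\sin^2\beta y$. So a vertical
displacement between bounded heights changes $\log|\s|$ by $O(x^{-2})$. In
passing from a point of $\Sigma$ to a target, $\log|\s(\theta-\xi)|$ increases
for every real $\xi$, and it increases by at least $c$ if $|x-\xi|\le1$.

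Now pass from a point of $\partial\Sigma\setminus\mathcal B$ to its better
target. The losses from $u$ and from the mass on $|x|>X$ are at most
$C/(1+(X-|x|)^2)$. The loss from the last term of $W$ is at most
$CA/(x-x_1)^2$. For a large $C_1$, independent of $A$ and $B$, the gain from
the mass on $[-X,X]$ exceeds them all. So $W$ strictly increases.

The mass of $\nu$ is at most $C+\pi C_1A/B$. Choose $B\ge2\pi C_1$, and then
$A$ so large that this mass is less than $A$. Since $m\ge0$, $W$ then tends to
$-\infty$ at both ends of the cylinder. By the maximum principle, the supremum
of $W$ outside $\Sigma\cup\mathcal B$ is attained on $\partial\mathcal B$.

Put $u_1=\max_{\mathcal B}u$, and let $3\mathcal B$ be the box with $B$
replaced by $3B$. The function $W-u$ has bounded oscillation on
$3\mathcal B\setminus\mathcal B$. Using the targets inside $\Sigma$, we obtain
$u\le u_1+C$ on $3\mathcal B$. Similarly, $u\ge u_1-C$ at some point of
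$\mathcal B\setminus\Sigma$, and at its conjugate.

If $|x_1|<X-B$, then $u$ is subharmonic near these points, on each side of the
string lines. Otherwise $L\rho\le C$ on $3\mathcal B$, and $u$ is subharmonic
throughout, up to a potential that is bounded together with its gradient. In
both cases, the Riesz representation gives the remaining claims.
\end{proof}

\subsection{Choosing a cut}

Put $h'=h-k\pi$, so that $h'=\pi kg/\beta\ge\pi$.

\begin{lemma}\label{cut}
We have $m\le C$. For each $R\ge1$, there is a unit interval in $[R,CR]$ with
the following property. For $x_0$ in this interval, the mean $\lambda$ of
$v(x_0+iy)$ over $k\pi/2\le y\le h-k\pi/2$ is real, and as $L\to\infty$,
\[
|\lambda|h'\le C,\qquad
\int_{k\pi/2}^{h-k\pi/2}|v(x_0+iy)-\lambda|^2dy\le C/R+o(1).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{local}, there is a curve $\mathfrak c$ of bounded local length
across $|x|\le X$, at heights between $k\pi/2-\pi/4$ and $k\pi/2-\pi/8$, such
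that $\mathfrak c$ and $\mathfrak c-ik\pi$ stay at distance $c$ from the roots.
Join them by vertical sides in $X-1\le|x|\le X$ with the same property. On the
resulting contour, $|v|\le C$.

Put $J(\theta)=v(\theta)-v(\theta-ik\pi)$. By (\ref{glue}) and Cauchy's
estimate, $|J|\le Ce^{|x|-X}$ on $\mathfrak c$. (Where $\mathfrak b$ is not
small, $X-|x|$ is bounded and this is trivial.) Therefore the integral of $v$
round the contour is $O(1)$, and the contour encloses $kL/2+O(1)$ roots. Hence
$m\le C$, and at most $C$ roots lie outside. By symmetry, at most $C$ roots
have height at distance more than $k\pi/2-\pi/8$ from $h\Z$.

Redraw $\mathfrak c$ along the whole line $y=k\pi/2$, with small detours that
keep it and its translate away from these roots. The bound on $J$ persists for
$|x|\le X$. Choose $x_0$ at distance at least $R$ from the real parts of these
roots.

For $|x|\ge X$, write $v=v_1+v_2$. Here $v_1$ collects the terms $\s'/\s$ from
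the roots outside the first contour, and from the density $L\rho$, cut off
smoothly between $|x|=X-2$ and $|x|=X-1$. Its contribution to $J$ has bounded
$L^1$ norm. The function $v_2$ is holomorphic outside that contour and bounded
on it. So $|v_2|\le C$ and $|v_2'|\le C/(|x|-X)$. It follows that
\[
\int_{\mathfrak c}\frac{|J|\,|d\theta|}{|x-x_0|^{1/2}}\to0,\qquad
\int_{\mathfrak c,\,x>x_0}J\,d\theta=O(1).
\]
In the second integral, the contribution of $v_2$ reduces to two vertical
integrals by Cauchy's theorem.

Identify the edges of the region between $\mathfrak c$ and $\mathfrak c+ih'$.
On the resulting cylinder, $v$ has at most $C$ poles, and has the jump $J$
across $\mathfrak c$. By Cauchy's formula, $v$ is a constant plus the
corresponding superposition of the kernels
$(\pi/h')\coth(\pi(\theta-\zeta)/h')$. On a vertical circle at distance $\xi$
from $\zeta$, Parseval's identity shows that the kernel minus its mean has
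squared $L^2$ norm at most $\pi/\xi$. Minkowski's inequality gives the $L^2$
estimate.

Finally, $v\to-\beta m$ as $x\to+\infty$. The residue theorem on $x>x_0$ then
gives $|\lambda|h'\le C$. By symmetry, $\lambda$ is real.
\end{proof}

\section{The sum rule}\label{SumSec}

\subsection{An exact identity}

Let $\Gamma$ be the line $x=x_0>0$, and assume that it contains no root. For a
measure $\nu$ on the cylinder, let $\nu_+$ and $\nu_-$ be its parts to the
right and left of $\Gamma$, with masses $n_\pm$. On $\Gamma$, put
\[
\ell_\pm(\theta)=\int\log(1-e^{\pm2\beta(\theta-\zeta)})\,d\nu_\pm(\zeta),\qquad
\ell=\beta(n_--n_+)\theta+\ell_++\ell_- .
\]
Let $\nu_Q$ count the roots, and let $\nu_b$ have density $L\rho$ on each
string line. Define $f=\ell_Q-\ell_b$. It is continuous on $\Gamma$, and
$f'=v$ off the string lines. Put
\[
r=L\int_{x_0}^\infty\rho,\qquad Z(\theta)=2\pi L\int_{x_0}^\theta\rho,\qquad
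\psi=\vp+2\pi r .
\]
Then $Z(\theta+i\pi)+Z(\theta)=4\pi r$, and $f(\theta+ih)-f(\theta)=i\pi d$,
where $d\in-m+2kr+2\Z$.

On $\Gamma$, equation (\ref{TQ}) becomes
\begin{equation}\label{TQf}
te^f=e^{\Lambda_+}e^{f^{[-2]}}+e^{\Lambda_-}e^{f^{[2]}} .
\end{equation}
For $|y|\le(k+1)\pi/2$, we claim that we may take
\begin{equation}\label{Lam}
\Lambda_\pm=\begin{cases}\pm i\psi&\text{if }\pm y\ge-(k-1)\pi/2,\\
\pm i\psi\mp iZ^{[\pm(k-1)]}&\text{otherwise.}\end{cases}
\end{equation}
Indeed, $\Lambda_\pm$ are continuous and piecewise analytic, and (\ref{coef})
gives their real parts. To find the constant in $\Lambda_+$, continue it to
$x=+\infty$ just above the top string line. Then
$\ell_b^{[-2]}-\ell_b\to-i\gamma kL/2+2\pi ir$, which gives $i\psi$. The
formula for $\Lambda_-$ follows by conjugation.

Let $\Gamma_+$ and $\Gamma_-$ be the upward segments $0\le y\le\pi/2$ and
$-\pi/2\le y\le0$ of $\Gamma$. On these, write $f_a(\theta)=f(\theta_a)$. Define
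\[
I_1=\frac1{2\pi}\int_{\Gamma_+}(f_k-f_0)\,dZ
+\frac1{2\pi}\int_{\Gamma_-}(f_1-f_{k+1})\,dZ,\qquad
I_2=\int_{x_0}^{x_0+ih}(f^{[2]}-f)\,df .
\]

\begin{lemma}\label{exact}
We have
\[
-2\pi ikr^2-2ikr\vp+i\vp(m+d)+\tfrac12i\gamma m^2+I_1-\frac{I_2}{2\pi i}\in2\pi i\Z .
\]
\end{lemma}

\begin{proof}
Put $\ell_*=\log(1-e^{-2\beta\theta})$ and
$\Pi=L(\ell_*^{[-k]}-\ell_*^{[k]})$. Define
\[
\mathcal S(\nu)=2in_+(\gamma n_--\gamma kL/2-\vp)
+\int(\Pi+\ell_-^{[2]}-\ell_-^{[-2]})\,d\nu_+ .
\]
Then (\ref{prod}) says that $\mathcal S(\nu_Q)\in2\pi i\Z$.

First we evaluate $\mathcal S(\nu_b)$. Let $\sigma_0=0$, and let
$\sigma_j(x)=2i\arg\s(x+ij\pi/2)$ for $1\le j\le2k$, with the argument in
$(0,\pi)$. Then $\sigma_j(x)+\sigma_j(-x)=2\pi i$ for $j\ge1$. A string at
$x>x_0$ contributes $-2ik\vp-L\sum_{j=1}^k\sigma_{2j-1}(x)$ to $\mathcal S$.
Together with a string at $\xi<x_0$, it contributes a further
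$\sum_{j=1}^k(\sigma_{2j}+\sigma_{2j-2})(x-\xi)$. By Poisson's formula,
$\rho*(\sigma_{2j}+\sigma_{2j-2})-\sigma_{2j-1}$ vanishes for $j\ge2$, and
equals $-2\pi i\int_x^\infty\rho$ for $j=1$. Integrating over all $\xi$ and
subtracting the range $\xi>x_0$, we obtain
\[
\mathcal S(\nu_b)=-2ikr\vp-i\pi r^2-i\pi(2k-1)r^2=-2ikr\vp-2\pi ikr^2 .
\]

For periodic functions, put
$\langle F,F_1\rangle=\frac1{2\pi i}\int_{x_0}^{x_0+ih}F\,dF_1$. This pairing
is antisymmetric and invariant under shifts. If $F$ is a series in negative
powers of $e^{2\beta\theta}$, then $\int F\,d\nu_+=-\langle F,\ell_+\rangle$
and $\langle F,\ell_-\rangle=0$. So the integral in $\mathcal S(\nu)$ equals
$-\langle\Pi+\mathring\ell^{[2]},\mathring\ell\rangle$, where
$\mathring\ell=\ell_++\ell_-$.

Now expand $\mathcal S(\nu_Q)-\mathcal S(\nu_b)$ in terms of
$\mathring f=f-\beta d\,\theta$. The masses of $\nu_Q$ are
$n_+=kr-(m+d)/2$ and $n_-=kL/2-m-n_+$. So the first term of $\mathcal S$
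contributes
\[
2ikr\gamma d+i\vp(m+d)+\tfrac12i\gamma(m^2-d^2).
\]
The linear term is
$\langle\mathring f,\Pi+\mathring\ell_b^{[2]}-\mathring\ell_b^{[-2]}\rangle$.
By (\ref{coef}) and (\ref{Lam}), the differential of the second entry is
$i\,dZ^{[\mp(k-1)]}$ on the two bands $|y\mp k\pi/2|\le\pi/2$, and is zero
elsewhere. Since $dZ^{[2]}=-dZ$, the linear term equals $I_1-2ikr\gamma d$.
The quadratic term is
$-\langle\mathring f^{[2]},\mathring f\rangle=-I_2/2\pi i+\frac12i\gamma d^2$.
Adding these gives the result.
\end{proof}

\subsection{Crossing the strings}

Between the string lines, $f$ need not be bounded, because some
$\sin j\vartheta_l$ may vanish. The next lemma shows that this does no harm.

Fix $l$. Consider a continuous, piecewise smooth function
$Y:[0,k+2]\to\mathbb C^*$ such that
\[
Y(\tau+1)+Y(\tau-1)=t(\tau)Y(\tau)\qquad(1\le\tau\le k+1).
\]
Assume that $t$ is close to $2\cos\vartheta_l$, and that
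$\varepsilon_0=Y(0)/Y(1)$ and $\varepsilon_1=Y(k+2)/Y(k+1)$ are small. Fix one
continuous branch of $\log Y$. For $0\le\tau\le1$, put
\[
Y_a=Y(a+\tau),\quad F_a=\log Y_a,\quad P_a=P_a(t(1+\tau),\dots,t(a+\tau)),\quad
\delta=\log((-1)^lP_k).
\]
The number $\eta=\log Y(k+1)-\log Y(1)$ is close to a point $\eta_0$ of
$i\pi l+2\pi i\Z$. Define
\begin{multline*}
\mathcal H(Y)=\int_0^1\Bigl(\sum_{a=0}^k(F_{a+1}-F_a)\,dF_a
-(F_{k+1}-F_0-\eta_0)\,dF_0-\delta\,d(F_{k+1}-F_0)\Bigr)\\
-(\eta-\eta_0)\int_0^1dF_{k+1}.
\end{multline*}

\begin{lemma}\label{inner}
There is a constant $\mathfrak h_l$, depending only on $k$ and $l$, such that
$\mathcal H(Y)\to\mathfrak h_l$ modulo $4\pi^2$ as
$\varepsilon_0,\varepsilon_1\to0$ and $t\to2\cos\vartheta_l$ in $C^1$.
\end{lemma}

\begin{proof}
Let $\mathcal U\subset\mathbb C^k$ be a small polydisc about
$(2\cos\vartheta_l,\dots,2\cos\vartheta_l)$, on which $P_k\ne0$. The $k$
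values of $t$, together with $Y_0$ and $Y_{k+1}$, determine $Y_1,\dots,Y_k$.
So $Y$ is a path in $\mathcal U\times(\mathbb C^*)^2$.

Induction gives $P_aY_a=Y_0+P_{a-1}Y_{a+1}$. Apply the identity
$d\log z\wedge d\log(1-z)=0$ with $z=Y_0/P_aY_a$, and sum over $a$. This gives
\[
\sum_{a=0}^kdF_a\wedge dF_{a+1}=dF_0\wedge dF_{k+1}-d\delta\wedge d(F_{k+1}-F_0)+\omega,
\]
where $\omega=\sum_{a=2}^kd\log P_{a-1}\wedge d\log P_a$. Where $P_a=0$, we
have $P_{a+1}=-P_{a-1}\ne0$, so the poles of $\omega$ cancel. Hence
$\omega=d\varpi$ for a holomorphic $1$-form $\varpi$ on $\mathcal U$. Adding
$\varpi$ to the first integrand of $\mathcal H$ makes it closed.

The variation of $\mathcal H+\int\varpi$ under a deformation of $Y$ therefore
comes from the endpoints. Using $F_a(1)=F_{a+1}(0)$, we find that it is
\[
(\eta-\eta_0-\delta(0))\frac{d\varepsilon_0}{\varepsilon_0}
-(\eta-\eta_0+\delta(1))\frac{d\varepsilon_1}{\varepsilon_1}
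+(\delta(0)-\delta(1))\,d\eta+\varpi(1)-\varpi(0).
\]
This is a closed $1$-form in the free variables
$t(1),\dots,t(k),\varepsilon_0,\varepsilon_1$. The relation
$P_kY_k=Y_0+P_{k-1}Y_{k+1}$ and its mirror image show that the first two
brackets vanish at $\varepsilon_0=0$ and $\varepsilon_1=0$ respectively. So the
form is $d\Xi$, with $\Xi$ holomorphic on a full polydisc in these variables.

Next, let a simple zero of $Y$ cross the interval at a point
$\tau_*\in(1,k+1)$. Only the term
$\int_0^{k+1}(\log Y(\tau+1)-\log Y(\tau))\,d\log Y(\tau)$ can jump. Let $z$ be
the increment of $\log Y$ across a small interval about $\tau_*$, and let
$z+z'$ be its increment from $\tau_*-1$ to $\tau_*+1$. The term depends on $z$
through $z^2/2+zz'$, up to an error that vanishes with the interval. When $z$
increases by $2\pi i$, the jump is thus $2\pi i(z+z'+i\pi)$. This lies in
$4\pi^2\Z$, because $Y(\tau_*+1)=-Y(\tau_*-1)$.

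Any two functions $Y$ are joined by a deformation with finitely many such
crossings. Indeed, the endpoint data form a connected set. With these data
fixed, the only homotopy invariants of the path are the windings of $Y_0$ and
$Y_{k+1}$. These can be changed by moving $\varepsilon_0$ and $\varepsilon_1$
round $0$. Hence $\mathcal H+\int\varpi-\Xi$ is constant modulo $4\pi^2$. In
the stated limit, $\int\varpi\to0$ and $\Xi$ converges.
\end{proof}

\subsection{Labels}

A \emph{label} is a quadruple $\ba=(m,n,j,\bar\jmath)\in\Z^2\times\mathbb R^2$.
For a label, define
\begin{equation}\label{Del}
w=\frac\vp\pi+\frac nk,\qquad
\Delta=\frac{(w-gm)^2}{4g}+j,\qquad
\bar\Delta=\frac{(w+gm)^2}{4g}+\bar\jmath,\qquad \epsilon=(-1)^{m+n}.
\end{equation}

\begin{proposition}\label{quant}
For each $K$ and each compact range of twists, there is a finite set
$\mathcal F_K$ of labels with the following property. Take any sequence of
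eigenvalues with $L\to\infty$, $\E\le K$ and $(\gamma_L,\vp_L)\to(\gamma,\vp)$.
Along a subsequence, the total spin is $m$, and (\ref{lim}) holds with the
values (\ref{Del}), for some $\ba\in\mathcal F_K$.
\end{proposition}

\begin{proof}
At fixed $L$, the spectrum is continuous in $(\gamma,\vp)$. So we may assume
that the parameters are generic and, by spin reversal, that $m\ge0$. Pass to a
subsequence with $m$ constant, along which Lemmas \ref{flat} and \ref{plateau}
apply. Below, $o(1)$ refers to $L\to\infty$ followed by $R\to\infty$.

Choose $x_0$ as in Lemma \ref{cut}. We can arrange that $\Gamma$ contains no
root, and that $\psi$ is as close as we please to $2\pi\Z$. Add to $f$ a linear
function whose slope is correspondingly small. This changes the expression in
Lemma \ref{exact} by $o(1)$, and allows us to assume $e^{i\psi}=1$ in
(\ref{TQf}).

Define $Y(\tau)=e^{f(\theta)}$, where $\theta=x_0+i\pi(\tau-1-k/2)$, except
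that we insert a factor $e^{iZ^{[-k-1]}}$ for $\tau\ge k+\frac32$, and a factor
$e^{-iZ^{[k+1]}}$ for $\tau\le\frac12$. By (\ref{TQf}) and (\ref{Lam}), $Y$
satisfies the recurrence of Lemma \ref{inner}, and $\delta=\log(\epsilon t_k)$.
By Lemma \ref{cut}, $\varepsilon_0$ and $\varepsilon_1$ are exponentially
small. So $\mathcal H(Y)\equiv\mathfrak h_l+o(1)$ modulo $4\pi^2$, and
$\eta=\eta_0+o(1)$.

Split $I_2$ into $I_2'$, over $-(k+2)\pi/2\le y\le k\pi/2$, and the remainder
$I_2''$. We have $F_a=f_a$, except that $F_{k+1}=f_{k+1}+iZ$ on $\Gamma_+$ and
$F_0=f_0-iZ$ on $\Gamma_-$. Substitute these into $\mathcal H$ and integrate by
parts. Using $Z(x_0+i\pi/2)+Z(x_0-i\pi/2)=4\pi r$, we obtain
\begin{multline*}
2\pi iI_1-I_2'=-\mathcal H+4\pi ir\eta_0-i\int\delta\,dZ
-\int(f_{k+1}-f_0-\eta_0)\,df_0\\
-\int\delta\,d(f_{k+1}-f_0)-(\eta-\eta_0)\int df_{k+1},
\end{multline*}
where the integrals are over $\Gamma_-\cup\Gamma_+$.

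The last two terms are $o(1)$. By Lemma \ref{cut} and the Cauchy-Schwarz
inequality,
\begin{gather*}
\int(f_{k+1}-f_0-\eta_0)\,df_0=-\pi^2\lambda^2+o(1),\qquad
I_2''=-\pi\lambda^2(h'-\pi)+o(1),\\
i\pi d=\eta_0+i\lambda h'+o(1).
\end{gather*}
By (\ref{lim}), $\int\delta\,dZ=-4\pi^2i\Delta+o(1)$.

Since $d\in-m+2kr+2\Z$ and $2r\in-\vp/\pi+2\Z+o(1)$, the formula for $d$ gives
$\lambda h'=-\pi kw+o(1)$. Here $w=\vp/\pi+n/k$, and $n$ is an integer with
$n\equiv m+l$ modulo $2$. It is bounded by Lemma \ref{cut}, so we may assume
that it is constant. This also gives $\epsilon=(-1)^{m+n}$.

Insert all this into Lemma \ref{exact}. The terms containing $\eta_0$ add up
to $\psi\eta_0/\pi$, which lies in $2\pi i\Z+o(1)$. The first two terms add up
to $ik\vp^2/2\pi$ modulo $2\pi i\Z+o(1)$. Dividing by $2\pi i$ and taking the
limit, we get
\[
\Delta+\frac{\mathfrak h_l}{4\pi^2}+\frac{k\vp^2}{4\pi^2}+\frac{\vp m}{2\pi}
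+\frac{\beta m^2}4-\frac{k\vp w}{2\pi}-\frac{\beta kw^2}{4g}\in\Z .
\]
As $\beta=1/k-g$, this says that
\[
j=\Delta-\frac{(w-gm)^2}{4g}\ \in\ -\frac{(m-n)^2}{4k}-\frac{\mathfrak h_l}{4\pi^2}+\Z .
\]
Finally, (F4) gives $t_k(i\pi/2)^L=e^{2i\vp m}$. So
$\Delta-\bar\Delta\in-\vp m/\pi+\Z$, that is, $j-\bar\jmath\in mn/k+\Z$. Since
$m$, $n$, $\Delta$ and $\bar\Delta$ are bounded, only finitely many labels
occur.
\end{proof}

\section{Multiplicities}\label{MultSec}

\subsection{Deforming the model}

Write $E_\ba=\Delta+\bar\Delta=w^2/2g+gm^2/2+j+\bar\jmath$.

\begin{lemma}\label{deform}
There are integers $D_L(\ba)\ge0$, independent of $\gamma$ and $\vp$, with the
following property. Fix $\gamma$, $\vp$, and any $K$ outside a discrete set.
For large $L$, the eigenvalues with $\E<K$ can be matched with the labels that
have $E_\ba<K$, the label $\ba$ being used $D_L(\ba)$ times. Matched
eigenvalues have total spin $m$, and satisfy (\ref{lim}) and (\ref{Del}). For
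each label and large $L$,
\[
D_L(m,n,j,\bar\jmath)=D_L(m,n+k,j,\bar\jmath)=D_L(-m,-n,j,\bar\jmath).
\]
\end{lemma}

\begin{proof}
A diagonal unitary transformation spreads the twist equally over the bonds.
Then $H$ commutes with the ordinary translation $\Omega$, and
$\|\partial_\vp^2H\|\le C/L$. Also
$t_k(i\pi/2)=(-1)^{kL/2}e^{2i\vp m/L}\Omega$. Decompose the space into blocks
on which $m$ and $\Omega$ are constant. The blocks do not depend on $\gamma$ or
$\vp$.

By (\ref{lim}), the label $\ba$ belongs to the block with
\[
\Omega=(-1)^{kL/2+m+n}\exp\bigl(-2\pi i(j-\bar\jmath-mn/k)/L\bigr).
\]
Conversely, the block and the limit of $\E$ determine the limit (\ref{lim}).
By Proposition \ref{quant}, each $\E\le K$ is within $o(1)$ of $E_\ba$ for some
$\ba\in\mathcal F_K$ of its block, uniformly in the parameters.

Fix $\ba$, and take $K>E_\ba+1$ throughout the range of parameters. Call
$(\gamma,\vp)$ \emph{regular} if $E_\ba\ne E_{\ba'}$ for all other
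$\ba'\in\mathcal F_K$ of the same block. The difference $E_\ba-E_{\ba'}$ is a
non-zero affine function of $\vp$. So for each $\gamma$, only finitely many
twists are irregular. Near a regular point, and for large $L$, the number of
energies in the block that are close to $E_\ba$ is constant, by continuity.

We claim that this number is the same on both sides of an irregular twist
$\vp_0$. Let $A(z)$ be the operator $\E+C$ on the block, at twist $\vp_0+z$.
By Lemma \ref{size}, we may choose $C$ so that $A(z)\ge1$. We have
$A(z)=A_0+zA_1+O(z^2)$ in norm, uniformly in $L$. Taking $z=\pm1$ gives
$\pm A_1\le CA_0$. Therefore
\[
A(z)^{-1}=A_0^{-1}+zA_2+O(z^2),\qquad\|A_2\|\le C .
\]
Near $a_0=1/(E_\ba+C)$, the spectrum of $A_0^{-1}$ is a cluster of width
$o(1)$, separated from the rest by a fixed gap. First-order perturbation theory
shows that the cluster becomes $a_0+zb_i+O(z^2)+o(1)$. The $b_i$ are the
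eigenvalues of the compression of $A_2$. So, to this accuracy, the clusters at
$z$ and $-z$ are mirror images. The labels that meet at $\vp_0$ have distinct
slopes $\partial_\vp E$. Fixing a small $z$ and letting $L\to\infty$ proves the
claim.

Cover $[0,\pi/(k+1)]$ by finitely many intervals, on each of which some twist
is regular. It follows that the number is the same at any two regular points
once $L$ is large. This defines $D_L(\ba)$. At an irregular point, the same
perturbation estimate shows that the multiplicities add. The two symmetries
come from $\vp\to\vp+\pi$, which changes $T_k$ by at most a sign, and from spin
reversal.
\end{proof}

\subsection{Exchanging rows and columns}

We do not yet know that $D_L(\ba)$ is bounded. Fix $\gamma$. For
$-1\le\theta\le1$, define
\[
\mathsf Z(L,M;\vp,\vp')=\sum e^{2i\vp'm}\,t_k(\theta)^M,
\]
where the sum is over all eigenvalues of the chain with length $L$ and twist
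$\vp$. This is a normalised partition function on the torus. Since $R_k$
commutes with the flip, reflection in the diagonal gives
\begin{equation}\label{swap}
\mathsf Z(L,M;\vp,\vp')=\mathsf Z(M,L;\vp',\vp).
\end{equation}
As $t_k(\theta)$ is real, $|\mathsf Z|$ does not decrease when $\vp'$ is
replaced by $0$. By (\ref{swap}), the same holds for $\vp$.

Let $B_L$ be the maximum of $1$ and of the numbers $\mathsf Z(M,M;0,0)$, for
$M\le L$ and $-1\le\theta\le1$. By Lemma \ref{size},
$|t_k(\theta)|\le e^{C/L}$. Together with (\ref{swap}), this gives
\begin{equation}\label{tight}
|\mathsf Z(M,M';\vp,\vp')|\le e^{C(M/M'+M'/M)}B_L\qquad\text{if }\min(M,M')\le L .
\end{equation}

\begin{lemma}\label{period}
Any sequence $L\to\infty$ has a subsequence along which $D_L(\ba)/B_L$ has a
finite limit $D(\ba)$ for every label. If $M/L\to\xi>0$, then uniformly in
$\theta$,
\begin{equation}\label{Zlim}
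\frac{\mathsf Z(L,M;\vp,\vp')}{B_L}\to\sum_\ba D(\ba)\,e^{2i\vp'm}q^\Delta\bq^{\bar\Delta},
\qquad q=e^{-2\pi\xi e^\theta},\quad\bq=e^{-2\pi\xi e^{-\theta}} .
\end{equation}
The series
$\mathcal Y_{m-n,m+n}=\sum_{j,\bar\jmath}D(m,n,j,\bar\jmath)q^j\bq^{\bar\jmath}$
satisfy
\[
\mathcal Y_{\mu+k,\bar\mu\pm k}=\mathcal Y_{\mu,\bar\mu}=\mathcal Y_{-\mu,-\bar\mu}.
\]
\end{lemma}

\begin{proof}
Each eigenvalue with label $\ba$ contributes at least a fixed positive amount
to $\mathsf Z(L,L;0,0)$. So $D_L(\ba)/B_L$ is bounded, and we may extract
limits. By Lemmas \ref{size} and \ref{flat}, the eigenvalues with $\E>K$ have
$|t_k(\theta)|\le e^{-K'/L}$, where $K'\to\infty$ with $K$. Apply
(\ref{tight}) with about $M/2$ rows. It shows that their contribution to
$\mathsf Z/B_L$ is uniformly small for large $K$. This proves (\ref{Zlim}).

The same argument applies to the chains of length $M\sim\xi L$, for each
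rational $\xi\le1$, still normalised by $B_L$. Along a further subsequence, it
gives series $\mathcal Y^{(\xi)}$. By Lemma \ref{deform}, all these series are
$k$-periodic in $n$, and invariant under $(m,n)\to(-m,-n)$. It remains to prove
that $\mathcal Y$ is $k$-periodic in $m$.

Put $a=\xi e^\theta$ and $\bar a=\xi e^{-\theta}$. A Gaussian integral shows
that the coefficient of $e^{2i\vp'm+2i\vp m'}$ in the limit (\ref{Zlim}) is
\[
\sqrt{\frac{2g}{a+\bar a}}\,
\exp\Bigl(-\frac{2\pi g}{a+\bar a}\bigl(a\bar am^2+m'^2+imm'(a-\bar a)\bigr)\Bigr)
\sum_{n\bmod k}e^{2\pi inm'/k}\,\mathcal Y_{m-n,m+n}.
\]
Call the last sum $\widehat{\mathcal Y}_{m,m'}(a,\bar a)$. It is $k$-periodic
in $m'$. The exponential is unchanged under
$(a,\bar a,m,m')\to(1/\bar a,1/a,m',m)$. Hence (\ref{swap}) gives
\[
\widehat{\mathcal Y}_{m,m'}(a,\bar a)
=\sqrt{a\bar a}\;\widehat{\mathcal Y}^{(\xi)}_{m',m}(1/\bar a,1/a).
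\]
The right side is $k$-periodic in $m$. The points $(a,\bar a)$ that we have
used are dense in an open set, so the periodicity holds for the series.
\end{proof}

\subsection{Two seeds}

Let $\gamma=\pi P/N$, with $P$ co-prime to $N$. For $a,b\in\Z/N$, let
$\mathrm{Sp}(a,b)$ be the multiset of eigenvalues $t_k$, taken up to sign, with
total spin $m\equiv a$ and twist $\gamma b$.

\begin{lemma}\label{seed}
If $\gamma=\pi/(k+1)$, then $\mathrm{Sp}(a,b)=\mathrm{Sp}(b,a)$. If
$\gamma=\pi/(k+2)$, the same holds when $a,b\ne0$. For $b\ne0$,
$\mathrm{Sp}(0,b)$ then consists of $\mathrm{Sp}(b,0)$ and the one further
eigenvalue $t_k=\pm1$.
\end{lemma}

\begin{proof}
We follow \cite{ps}; see also \cite{hag} for $\gamma=\pi/(k+2)$. Let
$\gamma=\pi/N$, and use the coproduct
$S^+\otimes e^{i\gamma S}+e^{-i\gamma S}\otimes S^+$. On tensor products of the
$V_j$ with $j<N$, we have $(S^+)^N=0$. Let $b-a\equiv d$ with $0<d<N$. The
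weight spaces with $m\equiv a$ and $m\equiv b$ form a complex, whose
differentials are alternately $(S^+)^d$ and $(S^+)^{N-d}$.

We use three standard facts \cite{ps,cp}. First, $V_{N-1}$ and its tensor
products with other modules are free over $\mathbb C[S^+]/(S^+)^N$, so that
their complexes are exact. Second, for $N=k+2$, the module $V_k\otimes V_k$ is
the direct sum of $V_0$ and a free module. Third, for $N=k+2$, we have
$V_1\otimes V_k\cong V_{k-1}\oplus V_{k+1}$.

Intertwiners are chain maps. Let $\mathcal R_\vp$ move the first tensor factor
to the last place, and apply $e^{2i\vp S}$ to it. Expanding $(S^+)^d$ by the
quantum binomial theorem shows that, on weight $m$,
\[
(S^+)^d\,\mathcal R_{-\gamma(m+d)}=\mathcal R_{-\gamma m}\,(S^+)^d .
\]
So this rotation is also a chain map, up to sign.

After a gauge transformation that cancels in the trace, $R_1$ followed by the
flip is an intertwiner $V_1\otimes V_k\to V_k\otimes V_1$. Up to sign, $T_1$ is
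then a composite of four chain maps. Insert a singlet of $V_1\otimes V_1$ on
the left; carry its second factor through the chain by these intertwiners;
rotate its first factor to the right end; and contract the two. The twists are
$\pm\gamma b$ on the weights $m\equiv a$, and $\pm\gamma a$ on the weights
$m\equiv b$, with a common sign. By spin reversal, this sign is immaterial.
Thus the difference between $\mathrm{Sp}(a,b)$ and $\mathrm{Sp}(b,a)$ is the
spectrum on the homology.

For $N=k+1$, the homology vanishes. For $N=k+2$, it is that of $V_0$, which is
one-dimensional if $a$ or $b$ is $0$, and vanishes otherwise.

In the latter model, the intertwiner acts on $V_{k-1}$ by a multiple of
$\s^{[-k-2]}(\theta)$, that is, of $\cosh\beta\theta$. Expand $T_1$ according
to the summand that is used at each site. A term that uses $V_{k+1}$ factors
through an exact complex, and so vanishes on homology. Hence $T_1$ acts there
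by a multiple of $(\cosh\beta\theta)^L$, and $\theta\to\infty$ fixes the
multiple. By (\ref{bal}), $\kappa=\beta^{-1}\cosh\beta\theta$ at this $\gamma$.
So $t=\pm2\cos(\pi b/(k+2))$, and $t_k=\pm1$.
\end{proof}

Let $W(a,b)=\sum_{m\equiv a}D(\ba)q^\Delta\bq^{\bar\Delta}$, at twist
$\gamma b$. This is the limiting generating function of $\mathrm{Sp}(a,b)$,
divided by $B_L$. Put $\bar N=N-kP$, so that $g=\bar N/kN$.

\begin{lemma}\label{W}
With $s=a+b$ and $\bar s=a-b$,
\[
W(a,b)=\sum_{r+\bar r\equiv0\ (2\bar N)}\mathcal Y_{s-r,\bar s-\bar r}\;
q^{(Nr-\bar Ns)^2/4kN\bar N}\,\bq^{(N\bar r-\bar N\bar s)^2/4kN\bar N}.
\]
\end{lemma}

\begin{proof}
Write $m=a+Ni$, and substitute $r=s-m+n+kPi$ and $\bar r=\bar s-m-n+kPi$ in
(\ref{Del}). Then $r+\bar r=-2\bar Ni$. By Lemma \ref{period}, shifting both
indices of $\mathcal Y$ by $kPi$ has no effect.
\end{proof}

\section{Conformal spectra}\label{ResSec}

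\subsection{Results}

Put $A_{r,N}(z,q)=\sum_{\nu\equiv r\,(2N)}q^{\nu^2/4N}(z^\nu-z^{-\nu})$. By the
Weyl-Kac formula \cite{kac}, the level-$k$ characters of $\widehat{sl}_2$ are
\[
\chi_l(z,q)=\frac{A_{l+1,k+2}(z,q)}{A_{1,2}(z,q)}
=\sum_{\mu\in\Z}c^l_\mu(q)\,q^{\mu^2/4k}z^\mu\qquad(0\le l\le k).
\]
The string functions satisfy $c^l_\mu=c^l_{-\mu}=c^{k-l}_{\mu+k}$. For a label
$\ba=(m,n,j,\bar\jmath)$, define
\[
D^*(\ba)=\text{the coefficient of }q^j\bq^{\bar\jmath}\text{ in }
\sum_{l=0}^kc^l_{m-n}(q)\,c^l_{m+n}(\bq).
\]
Define $\Delta$ and $\bar\Delta$ by (\ref{Del}), with $g=1/k-\gamma/\pi$.

\begin{theorem}\label{main}
Let $k\ge1$, $0\le\gamma\le\pi/(k+1)$ and $\vp\in\mathbb R$. Let $K$ differ
from $\Delta+\bar\Delta$ for all labels with $D^*(\ba)\ne0$. For all large even
$L$, the eigenvalues with $\E<K$ are in bijection with the labels that have
$\Delta+\bar\Delta<K$, each label being counted $D^*(\ba)$ times. The
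eigenvalue with label $\ba$ has total spin $m$, and
\[
t_k(\theta)=(-1)^{m+n}\exp\Bigl(-\frac{2\pi}L
\bigl(\Delta e^\theta+\bar\Delta e^{-\theta}\bigr)+o(1/L)\Bigr),
\]
locally uniformly for $|y|\le\pi/2$. Its energy is
$Le_\infty+2\pi^2(\Delta+\bar\Delta)/L+o(1/L)$.
\end{theorem}

Recall that $t_k(i\pi/2)$ is the eigenvalue of the twisted translation, up to
sign. The next result therefore covers tori of every shape.

\begin{theorem}\label{torus}
Let $L,M,M'$ be even, with $L\to\infty$, $M/L\to\xi>0$ and $M'/L\to\xi'$. Put
$q=e^{-2\pi(\xi+i\xi')}$, and let $\bq$ be its conjugate. Summing over all
eigenvalues,
\[
\sum e^{2i\vp'm}\,t_k(0)^M\,t_k(i\pi/2)^{M'}\to
\sum_\ba D^*(\ba)\,e^{2i\vp'm}q^\Delta\bq^{\bar\Delta}.
\]
For $\gamma=\vp=\vp'=0$, the limit is $\sum_{l=0}^k|\chi_l(1,q)|^2$.
\end{theorem}

Now let $p<p'$ be co-prime positive integers, and let
$\gamma=\pi(p'-p)/p'\le\pi/(k+1)$. The critical Forrester-Baxter model has
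heights $1,\dots,p'-1$, and neighbouring heights differ by one. Its face
operator is $\s^{[1]}-\s^{[-1]}e_i$. The Temperley-Lieb generator $e_i$
vanishes unless $h_{i-1}=h_{i+1}$. In that case, it replaces $h_i$ by each
allowed $h_i'$, with weight $\sin\gamma h_i'/\sin\gamma h_{i-1}$.

Up to a gauge transformation, the six-vertex weights have the same form in the
vertex representation of the $e_i$. Fusion uses only these operators and the
Jones-Wenzl projectors. Carrying it out on heights gives the $k\times k$ fused
model \cite{djkmo,tp}. We normalise its periodic transfer matrix in the same
way as $t_k$. With $\bar p=p'-k(p'-p)$, define the branching functions
\[
b^l_{r,s}(q)=F^l_{r,s}(q)-F^l_{r,-s}(q),\qquad
F^l_{r,s}(q)=\sum_{r'\equiv r\ (2\bar p)}c^l_{s-r'}(q)\,
q^{(p'r'-\bar ps)^2/4k\bar pp'} .
\]

\begin{theorem}\label{rsos}
Theorems \ref{main} and \ref{torus} (with $\vp'=0$) hold for the fused
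Forrester-Baxter model. Its eigenvalues are counted with algebraic multiplicity
and taken up to sign, and the pairs $(\Delta,\bar\Delta)$ have the generating
function
\[
\sum_{l=0}^k\ \sum_{r=1}^{\bar p-1}\ \sum_{s=1}^{p'-1}b^l_{r,s}(q)\,b^l_{r,s}(\bq).
\]
\end{theorem}

For $k=1$, the non-zero $b^l_{r,s}$ are the characters $\chi^{p,p'}_{r,s}$ of
\cite{fw}, with their modular normalisation. For $p'=p+1$, they are the
branching functions of
$(\widehat{sl}_2)_k\oplus(\widehat{sl}_2)_{p'-k-2}\supset(\widehat{sl}_2)_{p'-2}$.
The case $k=2$ of the latter is the unitary $N=1$ superconformal series.

\subsection{Carrying out the count}

\begin{proof}[Proof of Theorems \ref{main} and \ref{torus}]
Take a subsequence as in Lemma \ref{period}, along which $1/B_L$ has a limit
$\varrho$. Define
\[
\mathcal Z(z,\bar z)=\sum_{\mu,\bar\mu}\mathcal Y_{\mu,\bar\mu}\,
q^{\mu^2/4k}\bq^{\bar\mu^2/4k}z^\mu\bar z^{\bar\mu},\qquad
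\Theta_N(z,\bar z)=\sum_{r+\bar r\equiv0\ (2N)}q^{r^2/4N}\bq^{\bar r^2/4N}z^r\bar z^{\bar r}.
\]
The exponents in $\mathcal Z$ are those at $\gamma=\vp=0$. So $\mathcal Z$ has
finitely many terms below each total degree in $q$ and $\bq$. Such series form
an integral domain. For any of them, write
$F^-(z,\bar z)=F(z,\bar z)-F(z,1/\bar z)$.

Take $\gamma=\pi/N$ in Lemma \ref{W}, so that $\bar N=N-k$. We have
\[
\frac{(s-r)^2}{4k}+\frac{r^2}{4\bar N}=\frac{s^2}{4N}+\frac{(Nr-\bar Ns)^2}{4kN\bar N}.
\]
Thus $q^{s^2/4N}\bq^{\bar s^2/4N}W(a,b)$ is the coefficient of
$z^s\bar z^{\bar s}$ in $\mathcal Z\Theta_{N-k}$. Exchanging $a$ and $b$
changes the sign of $\bar s$. Since $D(\ba)$ does not depend on $\gamma$, both
seeds apply to the same $\mathcal Z$. Lemma \ref{seed} gives
\[
(\mathcal Z\Theta_1)^-=0,\qquad(\mathcal Z\Theta_2)^-=\varrho\,\Theta_{k+2}^- .
\]
As $\Theta_1^-=0$, the first identity gives $\mathcal Z^-=0$. The second then
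becomes $\mathcal Z\Theta_2^-=\varrho\,\Theta_{k+2}^-$. But
$\Theta_N^-=-\sum_{r=1}^{N-1}A_{r,N}(z,q)A_{r,N}(\bar z,\bq)$. Therefore
\[
\mathcal Z=\varrho\sum_{l=0}^k\chi_l(z,q)\chi_l(\bar z,\bq),
\qquad\text{that is,}\qquad D=\varrho D^* .
\]

Suppose that $B_L$ is unbounded. Choose a sequence along which
$B_L=\max_\theta\mathsf Z(L,L;0,0)\to\infty$. Then $\varrho=0$, and so $D=0$.
By (\ref{Zlim}), $\max_\theta\mathsf Z(L,L;0,0)/B_L\to0$, which is a
contradiction.

So $B_L$ is bounded, and $\varrho>0$. Every sequence then has a subsequence
along which $D_L(\ba)\to D^*(\ba)$. As these are integers,
$D_L(\ba)=D^*(\ba)$ for all large $L$. Theorem \ref{main} now follows from
Lemma \ref{deform}. Since $|t_k(i\pi/2)|=1$, the tail estimate in the proof of
Lemma \ref{period} gives Theorem \ref{torus}.
\end{proof}

\subsection{The restricted models}

\begin{proof}[Proof of Theorem \ref{rsos}]
We use the loop expansion of \cite{pas}. Consider the trace of a product of
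$M$ fused transfer matrices, with independent spectral parameters. It is a
linear combination of loop configurations on the torus, with the same
coefficients for the height model and for the vertex model. In both, a
contractible loop has weight $2\cos\gamma$. The number $2\nu$ of
non-contractible loops is even, because $L$ and $M$ are.

In the height model, a region between loops that has height $a$ and Euler
characteristic $\chi$ has weight $(\sin\gamma a)^\chi$. After the contractible
loops are removed, what remains is the trace of the $2\nu$th power of the
adjacency matrix. This is $\sum_{b=1}^{p'-1}(2\cos(\pi b/p'))^{2\nu}$.

Expand this as a sum over the orientations of the loops. If the net number of
oriented loops is $2\iota$, then the weight is
$\sum_{b=1}^{p'-1}e^{2\pi ib\iota/p'}$. It equals $p'-1$ if $p'$ divides
$\iota$, and $-1$ otherwise. In the vertex model, the spin fluxes $(m,m')$
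through the two basic cycles are $\iota$ times a primitive vector, and the
twist inserts $e^{2i\vp m'}$. So the height trace is the sum of the vertex
traces with $p'\mid m$ over the twists $\gamma b$, $b\in\Z/p'$, minus the
untwisted vertex trace.

This holds for every even $M$ and all spectral parameters. Distinct characters
of a semigroup are linearly independent. So, up to sign, the spectrum of the
height model is the difference of multisets
\[
\sum_{b=1}^{p'-1}\bigl(\mathrm{Sp}(0,b)-\mathrm{Sp}(b,0)\bigr).
\]
Theorems \ref{main} and \ref{torus} apply to each term.

Now use Lemma \ref{W}, with $N=p'$, $P=p'-p$ and
$\mathcal Y_{\mu,\bar\mu}=\sum_lc^l_\mu(q)c^l_{\bar\mu}(\bq)$. Since
$F^l_{-r,-s}=F^l_{r,s}$, it gives
\[
W(0,s)-W(s,0)=\sum_{l=0}^k\sum_{r\bmod2\bar p}F^l_{r,s}(q)\,b^l_{r,s}(\bq).
\]
The terms $r=0$ and $r=\bar p$ vanish. Combining the terms $r$ and $-r$
completes the proof.
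\end{proof}

\end{document}
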